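\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\sE}{\mathscr E}
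\newcommand{\Jbar}{\overline{\mathcal J}}

\title{Compactified Jacobians and the proportion of odd hyperelliptic curves with only one rational point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $g \geq 4$. Among hyperelliptic curves of genus $g$ over $\bbQ$ with a marked Weierstrass point, we show that those with a second rational point have upper density less than $2^{3-g}$. In particular, a majority have only one rational point. As $g \to \infty$, the bound improves to $(4+o(1))2^{-g}$. The previous bound, due to Poonen and Stoll, was $(12g+20)2^{-g}$. The main new ingredient is a mass formula for the $2$-adic points of the Jacobians, obtained by integrating over the universal compactified Jacobian.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of results}

This paper concerns the rational points of a typical odd hyperelliptic curve. Fix $g \geq 2$, and let $\sE_g$ be the set of polynomials
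\[ f(x) = x^{2g+1} + a_2 x^{2g-1} + \dots + a_{2g+1} \in \bbZ[x] \]
that satisfy the following conditions:
\begin{enumerate}
\item $f$ has no repeated root.
\item There is no prime $p$ such that $p^{2i}$ divides $a_i$ for every $i$.
\end{enumerate}
The equation $y^2 = f(x)$ defines a smooth projective curve $C_f$ of genus $g$, with a rational Weierstrass point $\infty$. Every hyperelliptic curve of genus $g$ over $\bbQ$ with a marked rational Weierstrass point occurs exactly once in this way. We order $\sE_g$ by the height $\Ht(f) = \max_i |a_i|_\infty^{1/i}$, and set
\[ \delta_g = \limsup_{X \to \infty} \frac{\#\{ f \in \sE_g : \Ht(f) < X,\ C_f(\bbQ) \neq \{\infty\} \}}{\#\{ f \in \sE_g : \Ht(f) < X \}}. \]

\begin{theorem}[Theorem \ref{thm_main}(1)]\label{thm_intro_explicit}
If $g \geq 4$, then $\delta_g < 2^{3-g}$. In particular, in every genus $g \geq 4$, a majority of the curves $C_f$ have no rational point other than $\infty$.
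\end{theorem}

\begin{theorem}[Theorem \ref{thm_main}(2)]\label{thm_intro_asymptotic}
We have $\limsup_{g \to \infty} 2^g \delta_g \leq 4$.
\end{theorem}

Both theorems rest on a local statement. For a monic separable $f \in \bbZ_2[x]$ of degree $2g+1$, let $J_f$ be the Jacobian of $C_f$. Let $c(f)$ be the index in $J_f(\bbQ_2)$ of the subgroup of line bundles that extend to line bundles on the Weierstrass model $y^2 = f(x)$.

\begin{theorem}[Theorem \ref{thm_mass}]\label{thm_intro_mass}
In every genus, the average of $c(f)$ with respect to Haar measure is at most $2$.
\end{theorem}

It is conjectured that $\delta_g = 0$ for all $g \geq 2$. We do not prove this. The constant $4$ in Theorem \ref{thm_intro_asymptotic} is the limit of the method used here; see Remark \ref{rmk_limit}.

\subsection{Context and method of proof}

Bhargava and Gross \cite{BG} determined the average size of the $2$-Selmer group of $J_f$. They also showed that its non-identity elements equidistribute in $J_f(\bbQ_2)/2J_f(\bbQ_2)$. Poonen and Stoll \cite{PS} combined this with a $2$-adic form of Chabauty's method. They proved that $\delta_g < 1$ for $g \geq 3$, and that
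\[ \delta_g \leq (12g+20)2^{-g}. \]
This inequality is non-trivial for $g \geq 7$, and gives a majority for $g \geq 8$. Shankar and Wang \cite{SW} obtained a bound of the same shape for curves with a marked non-Weierstrass point.

Our global argument is that of Poonen and Stoll. Let $\Lambda$ be the image of $J_f(\bbQ_2)$ under the logarithm. A non-torsion point of $C_f(\bbQ_2)$ determines a non-zero element of $\Lambda/2\Lambda$, its \emph{direction}, obtained by scaling its logarithm to be primitive. Dividing a rational point by $2$ as often as possible in $J_f(\bbQ)$ gives a non-zero Selmer element. The image of this element in $\Lambda/2\Lambda$ is either $0$ or the direction of the point. By equidistribution, this rarely happens if there are few directions. Poonen and Stoll bound the number of directions using the number of zeros of a differential, which is $2g-2$. That is the origin of the factor $g$ in their estimate.

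We count directions by locating the lattice $\Lambda$ instead. The curve $y^2 = f(x)$ is purely inseparable over $\bbP^1$ in characteristic $2$, so its Jacobian is killed by $2$. It follows that $\Lambda$ lies between $2L$ and $c(f)^{-1}L$, where $L$ is the Lie algebra of the Picard scheme of the Weierstrass model. The residue disc at infinity then has at most $c(f)$ directions. When $g$ is large, a residue calculation shows that it usually has just one.

The index $c(f)$ is the volume of $J_f(\bbQ_2)$. Its average is therefore the volume of the $\bbZ_2$-points of the universal compactified Jacobian. We show that this scheme is smooth along its special fibre. The natural volume form is defined outside codimension $2$, so it extends, and the average becomes a count of pairs $(E,\phi)$ on $\bbP^1_{\bbF_2}$.

Several of these tools have been used in related settings. The description of sheaves by pairs $(E,\phi)$ is the spectral correspondence of \cite{BNR}. The $p$-adic volumes of Hitchin fibrations are studied in \cite{GWZ}. Laga \cite{Laga} uses the smoothness of the universal compactified Jacobian, away from small primes, to construct integral orbits.

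Finally, we treat the $2$-adically integral points without logarithms. They are almost never divisible by $2$, so they give non-zero Selmer elements directly. This use of the descent map has precedents in \cite{Stoll} and \cite{Bha}.

\subsection{Organization of this paper}

In \S\ref{sec_model} we study the Weierstrass model over $\bbZ_2$ and compare the lattices $\Lambda$ and $L$. The mass formula is proved in \S\ref{sec_mass}. We count directions near infinity in \S\ref{sec_infinity}, and descent classes of integral points in \S\ref{sec_integral}. These sections are entirely local. The global input enters in \S\ref{sec_main}, where we deduce the main theorems.

\subsection{Notation}

Put $n = 2g+1$, and let $B = \bbA^n_{\bbZ_2}$ be the space of all monic polynomials $f = x^n + a_1x^{n-1} + \dots + a_n$. The symbols $\bbE$ and $\Prob$ refer to the Haar probability measure $df$ on $B(\bbZ_2)$. Polynomials of discriminant zero form a null set, and an individual $f \in B(\bbZ_2)$ is always assumed to lie outside it.

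From now on $|\cdot|$ is the $2$-adic absolute value, with $|2| = 1/2$. A bar over a polynomial or module denotes reduction modulo $2$. The hyperelliptic involution is $\iota$. We embed $C_f$ in $J_f$ by $P \mapsto [P - \infty]$, and drop the subscript $f$ when it is fixed.

\section{The Weierstrass model}\label{sec_model}

\subsection{Two lattices}

Let $f \in B(\bbZ_2)$. Define $\pi : \cC \to \bbP^1_{\bbZ_2}$ by gluing the charts
\[ y^2 = f(x), \qquad w^2 = f^*(u) := u + a_1u^2 + \dots + a_nu^{n+1}, \]
where $u = 1/x$ and $w = y/x^{g+1}$. Since $f$ has odd degree, the fibres of $\cC$ are geometrically integral. The section $\infty$ lies in the smooth locus. The surface $\cC$ is Cohen--Macaulay and regular in codimension $1$, hence normal. The global sections of its relative dualizing sheaf are the differentials $h\,dx/2y$, with $h \in \bbZ_2[x]$ of degree less than $g$.

The scheme $\cJ = \Pic^0_{\cC/\bbZ_2}$ is smooth and separated, with connected fibres and generic fibre $J$ \cite[Chs.\ 8--9]{BLR}. By definition,
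\[ c = c(f) = [J(\bbQ_2) : \cJ(\bbZ_2)]. \]
Duality gives identifications
\[ L := \Lie \cJ = H^1(\cC,\cO) = \Hom(\bbZ_2[x]_{<g}, \bbZ_2). \]
We write $\langle v,h \rangle$ for the value of $v \in L \otimes \bbQ_2$ on a polynomial $h$. The logarithm $J(\bbQ_2) \to L \otimes \bbQ_2$ has finite kernel, and its image is a lattice $\Lambda$.

\begin{lemma}\label{lem_unipotent}
The group $\cJ_{\bbF_2}$ is killed by $2$, and $\#\cJ(\bbF_2) = 2^g$.
\end{lemma}
\begin{proof}
Over $\overline{\bbF}_2$, the map $\pi$ is a homeomorphism, and the square of every local function comes from $\bbP^1$. So the square of a line bundle is pulled back from $\bbP^1$, and is trivial if it has degree $0$. The smooth connected commutative group $\cJ_{\bbF_2}$ is thus killed by $2$. It is therefore unipotent of dimension $g$, which gives the number of points.
\end{proof}

\begin{proposition}\label{prop_lattices}
We have $2L \subset \log \cJ(\bbZ_2) \subset L$. Consequently $2L \subset \Lambda \subset c^{-1}L$.
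\end{proposition}
\begin{proof}
Let $\cJ_j$ be the kernel of $\cJ(\bbZ_2) \to \cJ(\bbZ/2^j\bbZ)$. Formal coordinates $T$ at the identity identify $\cJ_j$ with $(2^j\bbZ_2)^g$ for $j \geq 1$. As for any commutative formal group over $\bbZ_2$, we have $\log \cJ_2 = 4L$.

By Lemma \ref{lem_unipotent}, multiplication by $2$ has the form $T \mapsto 2(T + G(T))$, where $G$ has integral coefficients and no terms of degree less than $2$. The map $T \mapsto T+G(T)$ permutes $(2\bbZ_2)^g$. Hence $2\cJ_1 = \cJ_2$, and so $\log \cJ_1 = 2L$. The proposition now follows from the inclusions $2\cJ(\bbZ_2) \subset \cJ_1 \subset \cJ(\bbZ_2)$.
\end{proof}

\subsection{Singular points}

There is a unique expression
\[ f = \alpha^2 + x\beta^2 + 2\gamma \]
in which $\alpha$ and $\beta$ have coefficients in $\{0,1\}$, $\deg \alpha \leq g$, $\beta$ is monic of degree $g$, and $\gamma \in \bbZ_2[x]$ has degree at most $2g$. As $f$ varies, $\bar\beta$ and $\bar\gamma$ are independent and uniformly distributed.

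We identify closed points $s$ of the affine part of $\cC_{\bbF_2}$ with irreducible polynomials in $\bbF_2[x]$. Let $d_s$ be the degree of $s$, and let $m_s$ be its multiplicity in $\bar\beta$. The affine special fibre has coordinate ring $\bbF_2[x, \bar\beta\sqrt{x}]$, with normalization $\bbF_2[\sqrt{x}]$. Thus the normalization of its local ring at $s$ is a discrete valuation ring, in which that local ring has $\bbF_2$-codimension $d_sm_s$. Define
\[ \Sigma(f) = \sum_s d_s m_s, \]
where $s$ runs over the points at which the surface $\cC$ is not regular.

\begin{lemma}\label{lem_singular}
We have $\Prob(c > 1) \leq 1/2$ and $\bbE\, \Sigma < 2$.
\end{lemma}
\begin{proof}
The surface is regular at $s$ if $m_s = 0$. Suppose that $m_s > 0$, and put $y' = y-\alpha$. The equation of $\cC$ becomes
\[ y'^2 + 2\alpha y' - x\beta^2 - 2\gamma = 0. \]
The first three terms lie in the square of the maximal ideal $(2,s,y')$ of $\bbZ_2[x,y']$. So $\cC$ fails to be regular exactly at the common factors of $\bar\beta$ and $\bar\gamma$.

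The probability that $\bar\beta$ and $\bar\gamma$ are coprime is $1/2$. Indeed, the sum of the Euler function over the monic polynomials of degree $g$ in $\bbF_q[x]$ is $q^{2g}-q^{2g-1}$. If $\cC$ is regular then every line bundle extends, so $c = 1$. This proves the first assertion.

For the second, note that $m_s > 0$ forces $d_s \leq g$. In that range, $s$ divides $\bar\gamma$ with probability $2^{-d_s}$. Also $\Prob(m_s \geq j) \leq 2^{-jd_s}$. There are at most $2^d/d$ points of degree $d$, so
\[ \bbE\, \Sigma \leq \sum_s \frac{d_s 2^{-d_s}}{2^{d_s}-1} \leq \sum_{d \geq 1} \frac{1}{2^d-1} < 2. \qedhere \]
\end{proof}

\begin{lemma}\label{lem_representatives}
Every class in $J(\bbQ_2)/\cJ(\bbZ_2)$ is represented by $D - (\deg D)\infty$, where $D$ is an effective divisor of degree at most $\Sigma(f)$ whose points have integral $x$-coordinates.
\end{lemma}
\begin{proof}
Represent the class by a divisor of degree $0$, and let $Z$ be its closure in $\cC$. The sheaf $I = \cO_\cC(Z)$ is reflexive. Hence, at each non-regular point $s$, the module $\bar I_s$ is torsion-free of rank $1$ over $\bar\cO_s$. Regard it as a fractional ideal, and choose $z \in I_s$ whose reduction has least possible valuation. Then $\bar z^{-1}\bar I_s$ lies between $\bar\cO_s$ and its normalization, so
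\[ \dim_{\bbF_2} \bar I_s/\bar z \bar\cO_s \leq d_sm_s. \]

Let $D_s$ be the part of $Z + \operatorname{div}(z)$ passing through $s$. It is effective and horizontal. Since $\bbZ_2$ is henselian, it meets the special fibre only at $s$. The module $I_s/z\cO_s$ is finite over $\bbZ_2$, of rank $\deg D_s$. Therefore $\deg D_s \leq d_sm_s$.

Put $D = \sum_s D_s$. Then $Z-D$ is Cartier at every non-regular point, hence everywhere. So $Z - D + (\deg D)\infty$ defines an element of $\cJ(\bbZ_2)$.
\end{proof}

\section{A mass formula}\label{sec_mass}

The purpose of this section is to prove the following theorem.

\begin{theorem}\label{thm_mass}
We have $\bbE\, c \leq 2$.
\end{theorem}

In this section only, $\cC$ and $\cJ$ denote the universal families over $B$. The fibres of $\cC \to B$ are geometrically integral and have planar singularities, and there is a section through the smooth locus. So there is a fine moduli scheme $\Jbar$, projective over $B$, of torsion-free sheaves of rank $1$ and degree $0$ \cite{AK}. It contains $\cJ$ as an open subscheme that is dense in every fibre \cite{AIK}.

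We use the following description of $\Jbar$. Given a sheaf $I$, put $E = \pi_*(I((g+1)\infty))$. This is a vector bundle of rank $2$ and degree $0$ on $\bbP^1$. Multiplication by $y$ gives a map $\phi : E \to E(g+1)$ with
\[ \tr \phi = 0, \qquad -\det\phi = f. \]
These identities can be checked where $I$ is invertible. Conversely, such a pair $(E,\phi)$ determines $I$, by the Cayley--Hamilton theorem. A section of $\cO(2g+2)$ comes from a point of $B$ exactly when its local expression at infinity is congruent to $u$ modulo $u^2$. Thus the total space $\Jbar$ classifies pairs $(E,\phi)$ with $\phi$ traceless and
\begin{equation}\label{eqn_jet}
-\det \phi \equiv u \pmod{u^2}.
\end{equation}

Over a field, write $E = \cO(k) \oplus \cO(-k)$ with $k \geq 0$, and
\[ \phi = \begin{pmatrix} p & q \\ r & -p \end{pmatrix}, \qquad -\det\phi = p^2+qr. \]
Here $p,q,r$ are sections of $\cO(g+1)$, $\cO(g+1+2k)$, $\cO(g+1-2k)$, respectively. Condition (\ref{eqn_jet}) forces $r \neq 0$, and so $2k \leq g+1$.

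\begin{lemma}\label{lem_smooth}
The scheme $\Jbar$ is smooth over $\bbZ_2$ at every point of its special fibre.
\end{lemma}
\begin{proof}
We must lift a pair $(E,\phi)$ along a small extension of local Artinian rings. The bundle $E$ lifts, because $\bbP^1$ is a curve. Over the residue field, the sheaf of traceless maps $E \to E(g+1)$ is a sum of three line bundles of non-negative degree. Its $H^1$ vanishes, so $\phi$ has a traceless lift.

It remains to adjust this lift to satisfy (\ref{eqn_jet}). For this it suffices that, over the residue field, the linear map
\begin{equation}\label{eqn_linear}
(p',q',r') \mapsto 2pp' + qr' + rq' \bmod u^2
\end{equation}
be surjective. The sections $q$ and $r$ cannot both vanish at infinity: otherwise $p$ would vanish there too, and $p^2+qr$ would vanish to order $2$. If $r(\infty) \neq 0$, then varying $q'$ gives surjectivity. If $r(\infty) = 0$, then $g+1-2k \geq 1$ and $q(\infty) \neq 0$, and we vary $r'$.
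\end{proof}

\begin{lemma}\label{lem_count}
We have $\#\Jbar(\bbF_2) \leq 2^{3g+2}$.
\end{lemma}
\begin{proof}
A torsion-free sheaf of rank $1$ on a geometrically integral projective curve has only scalar endomorphisms. So over $\bbF_2$, the group $\Aut E$ acts freely on the set of maps $\phi$ satisfying (\ref{eqn_jet}). This group has order $6$ if $k = 0$, and order $2^{2k+1}$ if $k \geq 1$.

For each $k$ with $2k \leq g+1$ there are $2^{3g+6}$ triples $(p,q,r)$. We claim that at most $3/16$ of them satisfy (\ref{eqn_jet}).

If $2k \leq g$, their reductions modulo $u^2$ are uniformly distributed. The value at infinity must be one of $(0,1,0)$, $(0,0,1)$, $(1,1,1)$, out of $8$ possibilities. The coefficients of $u$ must then satisfy one non-trivial affine linear equation. This gives the proportion $3/16$. If $2k = g+1$, then $r = 1$ and $q \bmod u^2$ is determined by $p$, so the proportion is $1/8$. Therefore
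\[ \#\Jbar(\bbF_2) \leq 2^{3g+6} \cdot \frac{3}{16} \cdot \Big( \frac16 + \sum_{k \geq 1} 2^{-2k-1} \Big) = 2^{3g+2}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_mass}]
The differentials $x^i\,dx/2y$, for $0 \leq i < g$, give a basis of the invariant differentials of $\cJ$ over $B$. Let $\eta$ be their exterior product. For $f \in B(\bbZ_2)$, the $|\eta|$-volume of $\cJ_f(\bbZ_2)$ is $2^{-g}\#\cJ_f(\bbF_2) = 1$, by Lemma \ref{lem_unipotent}. Hence $J_f(\bbQ_2)$ has volume $c(f)$.

The form $\Omega = \eta \wedge da_1 \wedge \dots \wedge da_n$ is a nowhere vanishing top form on $\cJ$ over $\bbZ_2$. Let $Y$ be the locus where $\Jbar$ is smooth over $\bbZ_2$. It has relative dimension $3g+1$ and contains $\cJ$. By Lemma \ref{lem_smooth}, it also contains every $\bbZ_2$-point of $\Jbar$.

The complement $Y - \cJ$ has codimension at least $2$ in $Y$. Indeed, its special fibre is nowhere dense in the special fibre of $Y$. Its generic fibre lies over the discriminant locus, with fibres of dimension less than $g$. It follows that $\Omega$ extends to a nowhere vanishing top form on $Y$.

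Properness gives $\Jbar_f(\bbZ_2) = J_f(\bbQ_2)$ whenever $f$ has non-zero discriminant. The remaining fibres form a null set. By Fubini's theorem and Weil's formula \cite[Theorem 2.2.5]{Weil},
\[ \bbE\, c = \int_{Y(\bbZ_2)} |\Omega| = \frac{\#\Jbar(\bbF_2)}{2^{3g+1}}. \]
Now apply Lemma \ref{lem_count}.
\end{proof}

\section{Points near infinity}\label{sec_infinity}

We return to a single polynomial $f \in B(\bbZ_2)$. If $v \in L \otimes \bbQ_2$ is non-zero, there is a unique $j \in \bbZ$ with $2^{-j}v \in \Lambda - 2\Lambda$. We call the class of $2^{-j}v$ in $\Lambda/2\Lambda$ the \emph{direction} of $v$. It does not change if we add an element of $2^{j+1}\Lambda$ to $v$.

The points $P \in C(\bbQ_2)$ that reduce to $\infty$ are parametrized by $w \in 2\bbZ_2$. On this disc, $u \in w^2\bbZ_2[[w^2]]$ and
\[ \frac{x^i\,dx}{2y} = -\frac{u^{g-1-i}\,dw}{(f^*)'(u)} \in \bbZ_2[[w^2]]\,dw. \]
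The disc maps into the formal group, so we may compute the logarithm by integrating term by term. Only odd denominators appear. We obtain
\begin{equation}\label{eqn_log}
\log P = -w F(w^2), \qquad F(T) \in L[[T]], \quad F(0) = e,
\end{equation}
where $\langle e,h \rangle$ is the coefficient of $x^{g-1}$ in $h$. In particular $F(w^2)$ is primitive in $L$, and $\log P \neq 0$ unless $P = \infty$. Let $R(f) \subset \Lambda/2\Lambda$ be the set of directions of the vectors $F(w^2)$, for $w \in 2\bbZ_2$.

\begin{theorem}\label{thm_directions}
We have $\bbE\, \#R \leq 19/12$ in every genus, and $\bbE\, \#R \to 1$ as $g \to \infty$.
\end{theorem}

\subsection{Counting directions}

\begin{lemma}\label{lem_directions}
\begin{enumerate}
\item We have $\#R \leq (c+10)/6$.
\item We have $\#R \leq 3\sqrt{c}$.
\item If $e \notin 2\Lambda$, then $\#R = 1$. This holds in particular when $c = 1$.
\end{enumerate}
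\end{lemma}
\begin{proof}
Let $2^k$ be the largest power of $2$ dividing $c$. By Proposition \ref{prop_lattices},
\[ 2^{k+2}L \subset 2^{k+1}\Lambda \subset 2L. \]
So the direction of a primitive vector of $L$ depends only on its class modulo $2^{k+2}L$.

It follows that the direction of $F(w^2)$ depends only on $(w/2)^2 \bmod 2^k$. The number of squares modulo $2^k$ is $1$ for $k = 0$, $(2^k+8)/6$ for even $k > 0$, and $(2^k+10)/6$ for odd $k$. This gives (1).

It also follows that we may discard the terms of $F$ of degree greater than $\lceil k/2 \rceil$, since $w^2 \in 4\bbZ_2$. The values of the truncated series lie in a subspace $W$ of dimension at most $\lceil k/2 \rceil+1$. Their directions lie in the image of $W \cap \Lambda$, which has at most $2^{(k+3)/2}$ elements. This gives (2).

Finally, $F(w^2) \in e+4L \subset e+2\Lambda$. If $e \notin 2\Lambda$, all these vectors have the direction of $e$.
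\end{proof}

\subsection{A residue calculation}

To show that $e \notin 2\Lambda$, it suffices to find a monic polynomial of degree $g-1$ that pairs integrally with $\Lambda$. We construct one by imposing vanishing along the divisors of Lemma \ref{lem_representatives}.

\begin{lemma}\label{lem_residue}
Let $D$ be an effective divisor of degree $d$ on $C$ whose points have integral $x$-coordinates. Let $a \in \bbZ_2[x]$ be the monic polynomial with divisor $D + \iota D - 2d\infty$. If $h \in \bbZ_2[x]_{<g}$ is divisible by $a^{2c^2}$, then
\[ \langle \log [D - d\infty], h \rangle \in \bbZ_2. \]
\end{lemma}
\begin{proof}
We also write $D$ for its closure in $\cC$. The class $c[D-d\infty]$ lies in $\cJ(\bbZ_2)$, and the special fibre is an integral principal divisor. So $cD$ is Cartier.

Line bundles on a semilocal scheme are trivial. Hence there is an affine open $V \subset \bbA^1_{\bbZ_2}$, containing the zero locus of $a$, such that $cD$ has an equation $\varphi$ on $U = \pi^{-1}(V)$. The product $\varphi \cdot \iota\varphi$ is a unit times $a^c$. The difference $\varphi - \iota\varphi$ lies in $2\cO(U)$. Therefore
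\[ (\varphi/\iota\varphi)^2 = 1+4\psi, \qquad \psi \in a^{-2c}\cO(U). \]
Let $U'$ be the complement of $D \cup \iota D$ in $\cC$. For the cover $\{U,U'\}$, the cocycle $1+4\psi$ defines the line bundle of $2c(D-\iota D)$. The class of this divisor is $4c[D-d\infty]$.

Exponentiating cocycles on the formal completion of $\cC$ gives a homomorphism $4L \to \cJ(\bbZ_2)$, by Grothendieck's existence theorem. Its derivative at $0$ is the identity, so it is inverse to the logarithm. Up to sign, we therefore have
\[ 4c \log[D-d\infty] = \sum_{j \geq 1} (-1)^{j-1}\frac{4^j}{j}\,[\psi^j] \quad \text{in } H^1(\cC,\cO). \]
The number $\langle [\psi^j],h \rangle$ is the class of the cocycle $\psi^j h\,dx/2y$ in the first cohomology of the dualizing sheaf, which is $\bbZ_2$. For $j \leq c$, this cocycle is regular on $U$, so its class vanishes. For $j > c$, the coefficient $4^j/j$ has valuation at least $j+1 \geq c+2$, so it is divisible by $4c$ in $\bbZ_2$. The lemma follows.
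\end{proof}

\begin{proposition}\label{prop_primitive}
If $2c^3\Sigma(f) < g$, then $e \notin 2\Lambda$.
\end{proposition}
\begin{proof}
Choose representatives $D_1,\dots,D_c$ for the classes in $J(\bbQ_2)/\cJ(\bbZ_2)$ as in Lemma \ref{lem_representatives}. Let $b$ be the product of the corresponding monic polynomials. Then $b^{2c^2}$ has degree at most $2c^3\Sigma(f) \leq g-1$. Multiply it by a power of $x$ to get a monic polynomial $h$ of degree $g-1$.

By Lemma \ref{lem_residue}, $h$ pairs integrally with the logarithm of each representative. By Proposition \ref{prop_lattices}, it pairs integrally with $\log \cJ(\bbZ_2)$. Thus $\langle \Lambda,h \rangle \subset \bbZ_2$, while $\langle e,h \rangle = 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_directions}]
By parts (1) and (3) of Lemma \ref{lem_directions}, together with Theorem \ref{thm_mass} and Lemma \ref{lem_singular},
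\[ \bbE\,\#R \leq \frac{\bbE\, c+5}{6} + \frac56 \Prob(c>1) \leq \frac76+\frac5{12} = \frac{19}{12}. \]
If $e \in 2\Lambda$, then Proposition \ref{prop_primitive} shows that $c$ or $\Sigma$ is at least $(g/2)^{1/4}$. Both have mean at most $2$, so $\Prob(e \in 2\Lambda) \leq 4(g/2)^{-1/4}$. Parts (2) and (3) of Lemma \ref{lem_directions} and the Cauchy--Schwarz inequality now give
\[ 1 \leq \bbE\,\#R \leq 1 + 3\,(\bbE\, c)^{1/2} \Prob(e \in 2\Lambda)^{1/2} = 1 + O(g^{-1/8}). \qedhere \]
\end{proof}

\section{Integral points}\label{sec_integral}

Let $A_f = \{(x,y) \in \bbZ_2^2 : y^2 = f(x)\}$. This is the complement in $C_f(\bbQ_2)$ of the disc studied in \S\ref{sec_infinity}. Let $N(f)$ be its image in $J(\bbQ_2)/2J(\bbQ_2)$, and put $t(f) = \#J(\bbQ_2)[2]$.

\begin{theorem}\label{thm_integral}
\begin{enumerate}
\item We have $\Prob(0 \in N) \leq 4^{1-g}$.
\item If $g \geq 4$, then $\bbE(\#N/t) < 1.28$.
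\item We have $\bbE(\#N/t) \to 0$ as $g \to \infty$.
\end{enumerate}
\end{theorem}

We recall the standard facts about descent that we need \cite{Sch}. Let $K = \bbQ_2[x]/(f)$, and let $\theta \in K$ be the class of $x$. There is an injective homomorphism
\[ J(\bbQ_2)/2J(\bbQ_2) \to K^\times/K^{\times 2}. \]
Its image consists of classes of square norm, and it sends a point $(x,y)$ with $y \neq 0$ to $x-\theta$. If $K$ is a product of $r$ fields, then $t = 2^{r-1}$. By Hensel's lemma,
\begin{equation}\label{eqn_t}
t(f) \geq 2^{\omega(\bar f)-1},
\end{equation}
where $\omega$ counts distinct irreducible factors.

Give $A_f$ the measure $\nu = |dx/2y| = |dy/f'(x)|$. On the set of triples $(f,x,y)$ with $(x,y) \in A_f$, the product $df\,d\nu$ is the Haar probability measure in the coordinates $(x,y,a_1,\dots,a_{2g})$. All the functions that we integrate against it are invariant under translation of $x$. We may therefore take $x = 0$ and
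\begin{equation}\label{eqn_pointed}
f(X) = X^n + a_1X^{n-1} + \dots + a_{2g}X + y^2,
\end{equation}
with $y,a_1,\dots,a_{2g}$ independent and Haar distributed.

\begin{lemma}\label{lem_fibres}
The fibre of $A_f \to N(f)$ through a point $(x_0,y_0)$ has measure at least $1/4$. If $|y_0| \geq |f'(x_0)|$, it has measure at least $1/2$.
\end{lemma}
\begin{proof}
Put $\kappa = |f'(x_0)|$. Recall that $1+z$ is a square in any finite extension of $\bbQ_2$ containing $z$, provided $|z| \leq 1/8$.

Suppose first that $|y_0| \geq \kappa/2$, so that $y_0 \neq 0$. If $x_0+z$ is a root of $f$, then $|y_0|^2 \leq \max(\kappa|z|,|z|^2)$. So every root is at distance at least $\epsilon|y_0|$ from $x_0$, where $\epsilon = 1$ if $|y_0| \geq \kappa$, and $\epsilon = 1/2$ otherwise.

Let $x \in \bbZ_2$ satisfy $|x-x_0| \leq \epsilon|y_0|/8$. Then $(x-\theta)/(x_0-\theta)$ is the square of a unit of $K$. Taking norms, we find two points of $A_f$ above $x$, with $|y| = |y_0|$. Both lie in the given fibre. These points form a set of measure
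\[ 2 \cdot \frac{\epsilon|y_0|/8}{|2y_0|} = \frac{\epsilon}{2}. \]

Suppose instead that $|y_0| \leq \kappa/4$. By Hensel's lemma, $f$ has a root $x_1 \in \bbZ_2$ with $|x_0-x_1| \leq \kappa/16$ and $|f'(x_1)| = \kappa$. The other roots are integral, so each is at distance at least $\kappa$ from $x_1$. For every $y$ with $|y| \leq \kappa/4$, there is a unique $x$ with $|x-x_1| \leq \kappa/16$ and $f(x) = y^2$. These points include $(x_0,y_0)$ and satisfy $|f'(x)| = \kappa$, so they form a set of measure $1/4$.

On this set, the square class of $x-\theta$ is constant in every factor of $K$ other than the one belonging to $x_1$. The norm condition determines the remaining component. So the whole set lies in one fibre; the point with $y = 0$ is included by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_integral}]
(1) By Lemma \ref{lem_fibres}, $\Prob(0 \in N)$ is at most $4$ times the average measure of the fibre above $0$. That average is the measure of the set of polynomials (\ref{eqn_pointed}) for which $-\theta$ is a square in $K$.

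Suppose that $-\theta = s^2$, and let $h \in \bbZ_2[U]$ be the characteristic polynomial of $s$. Then
\[ f(-U^2) = h(U)h(-U) = h_{\mathrm{even}}(U)^2 - h_{\mathrm{odd}}(U)^2. \]
Since $n$ is odd, we may choose the sign of $s$ so that $h(0) = y$. The set in question therefore lies in the image of the polynomial map
\[ \bbZ_2^n \to \bbZ_2^n, \qquad h \mapsto (a_1,\dots,a_{2g},h(0)). \]
Every partial derivative of every $a_i$ is divisible by $2$. So the Jacobian determinant has absolute value at most $4^{-g}$, and the image has measure at most $4^{-g}$.

(2) Define $W = 2$ if $|y| \geq |f'(x)|$, and $W = 4$ otherwise. Lemma \ref{lem_fibres} gives $\#N \leq \int_{A_f} W\,d\nu$. Hence $\bbE(\#N/t)$ is at most the mean of $W/t$ over the polynomials (\ref{eqn_pointed}), for which $f'(0) = a_{2g}$.

Among the $2^{m-1}$ polynomials of degree $m$ over $\bbF_2$ with constant term $1$, let $p_m$ be the proportion that are powers of an irreducible. Direct counting gives
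\[ p_8 = \frac{1+1+3+30}{128}, \qquad p_9 = \frac{1+2+56}{256}. \]
In general $p_m \leq 2/m + 2^{1-m/2}$. Indeed, there are at most $2^m/m$ irreducibles of degree $m$, and at most $2^{m/2}$ of degree at most $m/2$. For odd $n \geq 9$, we conclude that $p_n \leq 0.24$ and $p_{n-1} \leq 0.28$. We now apply (\ref{eqn_t}) in three cases.

Case 1: $y$ is odd. This has probability $1/2$, and $W = 2$. We have $t \geq 2$ unless $\bar f$ is a power of an irreducible. The contribution is at most
\[ \tfrac12 \cdot 2 \cdot \tfrac12(1+p_n) \leq 0.62. \]

Case 2: $y$ is even and $a_{2g}$ is odd. This has probability $1/4$, and $W = 4$. Here $\bar f = X f_1$ with $f_1(0) = 1$. So $t \geq 2$, and $t \geq 4$ unless $f_1$ is a power of an irreducible. The contribution is at most
\[ \tfrac14 \cdot 4 \cdot \tfrac14(1+p_{n-1}) \leq 0.32. \]

Case 3: $y$ and $a_{2g}$ are even. This has probability $1/4$. Given $\bar f$, the probability that $|y| < |a_{2g}|$ is $1/3$, so $W$ has conditional mean $8/3$. We have $t \geq 2$ unless $\bar f = X^n$, which has conditional probability $2^{2-n}$. The contribution is at most
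\[ \tfrac14 \cdot \tfrac83 \cdot \tfrac12(1+2^{-7}) < 0.34. \]
Adding the three contributions proves (2).

(3) The reduction of (\ref{eqn_pointed}) is uniformly distributed among monic polynomials of degree $n$ over $\bbF_2$. Since $W/t \leq 8 \cdot 2^{-\omega(\bar f)}$, it is enough to show that the mean of $2^{-\omega}$ tends to $0$. Fix $m$. For large $n$, the events $s \mid \bar f$, for irreducible $s$ of degree at most $m$, are independent. The mean is then at most $\prod_{d_s \leq m}(1-2^{-d_s-1})$. This product tends to $0$ as $m \to \infty$, because $\sum_s 2^{-d_s}$ diverges.
\end{proof}

\section{The main theorem}\label{sec_main}

We now pass from these local estimates to rational points. Recall that $\delta_g$ is the upper density of the set of $f \in \sE_g$ with $C_f(\bbQ) \neq \{\infty\}$.

\begin{theorem}\label{thm_main}
\begin{enumerate}
\item If $g \geq 4$, then $\delta_g < 2^{3-g}$.
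\item We have $\limsup_{g \to \infty} 2^g\delta_g \leq 4$.
\end{enumerate}
\end{theorem}

Write $Q_f = J_f(\bbQ_2)/2J_f(\bbQ_2)$. This group has order $2^g t(f)$, and the logarithm induces a surjection $Q_f \to \Lambda/2\Lambda$ with kernel of order $t(f)$. Let $S(f) \subset Q_f$ be the union of $N(f)$ and the preimage of $\{0\} \cup R(f)$. Then
\begin{equation}\label{eqn_size}
\frac{\#S(f)}{\#Q_f} \leq 2^{-g}\Big(1 + \#R(f) + \frac{\#N(f)}{t(f)}\Big).
\end{equation}
The next lemma is a variant of the criterion of Poonen and Stoll.

\begin{lemma}\label{lem_criterion}
Let $f \in \sE_g$, and suppose that $C_f(\bbQ) \neq \{\infty\}$. Then either $0 \in N(f)$, or some non-zero element of $\Sel_2(J_f)$ has image in $S(f)$.
\end{lemma}
\begin{proof}
Let $P \neq \infty$ be a rational point. If $P \in A_f$, its Selmer class maps into $N(f)$. This class is non-zero unless $0 \in N(f)$.

Otherwise $P$ reduces to $\infty$. By (\ref{eqn_log}), $\log P$ is non-zero and its direction lies in $R(f)$. In particular $P$ has infinite order. By the Mordell--Weil theorem, we can write $P = 2^jP'$ with $P' \in J_f(\bbQ) - 2J_f(\bbQ)$. The Selmer class of $P'$ is non-zero. Since $\log P' = 2^{-j}\log P$, its image in $\Lambda/2\Lambda$ is either $0$ or the direction of $\log P$.
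\end{proof}

Over the locus of non-zero discriminant in $B(\bbZ_2)$, the spaces $A_f$ and $J_f(\bbQ_2)$ form proper smooth families of $2$-adic manifolds. Multiplication by $2$ and the logarithm are local isomorphisms. It follows that the groups $Q_f$ form a finite covering space, and that the lattice $\Lambda$ is locally constant (compare \cite[\S 8]{PS}). The series $F(w^2)$ is continuous in $(f,w)$ and never zero. So $N(f)$, $R(f)$ and $S(f)$ are locally constant as well.

Let $B_0 \subset B$ be the subspace $a_1 = 0$. The following statement is our only input from the geometry of numbers. It is the upper bound contained in the averaging and equidistribution theorems of \cite[\S\S 11--12]{BG}.

\begin{theorem}[Bhargava--Gross]\label{thm_BG}
Let $f_0 \in B_0(\bbZ_2)$ have non-zero discriminant. Let $U$ be a sufficiently small compact open neighbourhood of $f_0$ that meets $\sE_g$, and identify $Q_f$ with $Q_{f_0}$ for $f \in U$. Then for every $\xi \in Q_{f_0}$,
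\[ \limsup_{X \to \infty} \frac{\sum_{f \in \sE_g \cap U,\ \Ht(f)<X} \#\{ s \in \Sel_2(J_f) - \{0\} : s \mapsto \xi \}}{\#\{ f \in \sE_g \cap U : \Ht(f)<X \}} \leq \frac{2}{\#Q_{f_0}}. \]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Put $M = \sum_{i=2}^{n} 2i$. The set $\sE_g$ equidistributes in the subset of $B_0(\bbZ_2)$ defined by minimality at $2$. This subset is compact and open, of measure $1-2^{-M}$.

Cover all but measure $\epsilon$ of it by finitely many disjoint sets $U$ as in Theorem \ref{thm_BG}, on each of which $N(f)$ and $S(f)$ are constant. The remainder is compact and open, so it contains a proportion $O(\epsilon)$ of $\sE_g$. Apply Lemma \ref{lem_criterion} on each $U$, sum Theorem \ref{thm_BG} over $\xi \in S(f)$, and let $\epsilon \to 0$. We obtain
\[ (1-2^{-M})\,\delta_g \leq \Prob(0 \in N) + 2\,\bbE\Big(\frac{\#S}{\#Q}\Big). \]
Here we have replaced averages over $B_0(\bbZ_2)$ by averages over $B(\bbZ_2)$. This is allowed because $n$ is a $2$-adic unit: translation of $x$ gives a measure-preserving bijection $B_0(\bbZ_2) \times \bbZ_2 \to B(\bbZ_2)$, and it does not change the quantities being averaged.

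By (\ref{eqn_size}) and Theorem \ref{thm_integral}(1),
\begin{equation}\label{eqn_final}
(1-2^{-M})\,\delta_g \leq 2^{1-g}\Big(2^{1-g} + 1 + \bbE\,\#R + \bbE(\#N/t)\Big).
\end{equation}
If $g \geq 4$, then Theorems \ref{thm_directions} and \ref{thm_integral}(2) bound the expression in parentheses by
\[ \tfrac18 + 1 + \tfrac{19}{12} + 1.28 < 3.99. \]
Since $M \geq 88$, this proves (1). As $g \to \infty$, the same expression tends to $2$, by Theorems \ref{thm_directions} and \ref{thm_integral}(3), and $M \to \infty$. This proves (2).
\end{proof}

\begin{remark}\label{rmk_limit}
The set $R(f)$ is never empty, since it contains the direction of the tangent vector at $\infty$. So the right-hand side of (\ref{eqn_final}) is always at least $4 \cdot 2^{-g}$. No sharper local estimate can improve the constant in Theorem \ref{thm_intro_asymptotic} by this route. To go further, one would have to exclude rational points that are divisible by a large power of $2$ in the Jacobian by some other means.
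\end{remark}

\end{document}
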